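\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathcal E}
\newcommand{\JJ}{\mathcal J}
\newcommand{\MM}{\mathcal M}
\newcommand{\FF}{\mathcal F}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\CC}{\mathcal C}
\newcommand{\RR}{\mathcal R}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\ez}{\mathbf e_3}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Per}{Per}

\title{Stable solitons on the free surface of a ferrofluid:\\ flux tubes and pinning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a deep ferrofluid of large permeability in a uniform vertical magnetic field has stable equilibria which are localised in both horizontal directions (`ferrosolitons'). They exist for an interval of field strengths far below the Rosensweig threshold, have large amplitude, and are local minimisers of the energy with respect to arbitrary three-dimensional perturbations. An energy barrier which is uniform in the permeability separates them from the flat state. The theory covers the linear magnetisation law and Langevin laws with large saturation; for the latter the surface is smooth. The proof shows that in a state of low energy the magnetic flux is drawn from the bulk through well separated thin tubes, none of which is weak, so that their number cannot change continuously.
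\end{abstract}

\section{Introduction}

\subsubsection*{Ferrosolitons}

A pool of ferrofluid loses its flat surface when a vertical magnetic field exceeds a critical strength (Cowley \& Rosensweig \cite{CR}). The transition is hysteretic, and Richter \& Barashenkov \cite{RB} discovered that below the critical field a brief local disturbance can leave behind a solitary spike which does not decay. These \emph{ferrosolitons} have been reproduced numerically (Lavrova \emph{et al.}\ \cite{LMT}), and stable patches of several spikes have also been observed (Lloyd \emph{et al.}\ \cite{LGRR}). The experiments raise a basic mathematical question: do the ferrohydrostatic equations have solutions which are both fully localised and stable?

\subsubsection*{Localised patterns theory}

Groves, Lloyd \& Stylianou \cite{GLS} constructed small localised solutions depending upon one horizontal variable, and Groves \& Horn \cite{GH} treated small doubly periodic patterns. Hill, Lloyd \& Turner \cite{HLT} gave a formal theory of small axisymmetric spots and rings. They expect these solutions to be unstable near onset, and postulate that a spot gains stability at a fold. Parini \& Stylianou \cite{PS} removed the smallness assumption by describing the ferrofluid as a set of finite perimeter. We use their framework, including its dual form; their results concern a bounded container and do not address localisation.

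More is known for model equations (see the review by Bramburger, Hill \& Lloyd \cite{BHL}, and Xie, Wu \& Xie \cite{XWX} for a recent computer-assisted result). The accepted explanation of stability is \emph{pinning} (Pomeau \cite{Po}): a pattern consists of discrete cells, and a barrier must be crossed to add or remove one. Near onset this barrier is exponentially small. We know of no previous proof that a stable localised ferrofluid surface exists.

\subsubsection*{Branched transport}

When the permeability is large, a thin tube of ferrofluid is a good conductor of magnetic flux. After optimising its radius, one finds that the energy needed to carry a flux $\theta$ over unit distance is proportional to $|\theta|^{2/3}$. Concave costs of this kind are the subject of branched transport (Xia \cite{Xia}, Bernot, Caselles \& Morel \cite{BCM}), and they also govern flux tubes in type-I superconductors (Conti \emph{et al.}\ \cite{CGOS}). We borrow the dyadic trees of that theory. The plan of finding local minimisers from the discreteness of a singular limit goes back to Kohn \& Sternberg \cite{KS}, although here we neither identify the limiting functional nor know its minimisers.

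\subsubsection*{The present contribution}

We consider a ferrofluid of infinite depth occupying a region $\Omega\subset\R^3$ beneath a non-magnetisable fluid, and write $X=(x,z)$ with $x\in\R^2$. The units are such that the surface tension, the permeability of free space and the product of gravity and the density difference are unity. A field of strength $s$ induces the magnetisation $M(s)$, where $M$ is smooth and odd with
\begin{equation}\label{law}
0<\dot M\le\mu-1 .
\end{equation}
The strength of the vertical field inside the flat layer $\Omega_0=\{z<0\}$ is $H$. We denote the total energy relative to $\Omega_0$ by $\JJ(\Omega)$, and call $\Omega$ \emph{admissible} if its surface, gravitational and magnetic parts are finite (see Section \ref{problem}).

\begin{theorem}\label{main}
There are absolute constants $\mu_\star,c_0>0$ such that for each $\mu\ge\mu_\star$ there exist $h_0\in[c_0,1/c_0]$ and $\iota>0$ with the following property. Suppose that $M$ satisfies \eqref{law} and
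\begin{equation}\label{near}
M(s)\ge(\mu-1-\iota)s,\qquad 0\le s\le 1/\iota,
\end{equation}
and that $h_0\le\mu^{3/8}M(H)\le(1+c_0)h_0$. Then there is an admissible set $\Omega$ such that the following statements hold.
\begin{itemize}
\item[(i)] $\JJ(\Omega')\ge\JJ(\Omega)$ for every admissible $\Omega'$ for which $|\Omega'\triangle\Omega|$ is sufficiently small.
\item[(ii)] Let $\Omega^t$, $0\le t\le1$, be admissible sets such that $\Omega^0=\Omega$, the map $t\mapsto1_{\Omega^t}-1_\Omega$ is continuous in $L^1(\R^3)$, and $\JJ(\Omega^t)\le\JJ(\Omega)+c_0$. Then $\JJ(\Omega^t)\ge\JJ(\Omega)$, and each $\Omega^t$ has positive volume above the height $c_0\mu^{1/4}$.
\item[(iii)] If $M$ is bounded, then $\Omega$ is connected, $\partial\Omega$ is a smooth embedded surface, and the ferrohydrostatic equations hold classically. Outside a compact set $\partial\Omega$ is a graph $\{z=\eta(x)\}$, where $\eta\in H^1$ and $\eta,\nabla\eta\to0$ as $|x|\to\infty$.
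\end{itemize}
\end{theorem}

The hypotheses hold for the linear law, and for the Langevin law
$$M(s)=M_{\mathrm s}\left(\coth(\gamma s)-\frac1{\gamma s}\right),\qquad\gamma=\frac{3(\mu-1)}{M_{\mathrm s}},$$
whenever the saturation $M_{\mathrm s}$ exceeds a threshold depending upon $\mu$. Part (iii) applies to the latter. For the linear law the Rosensweig instability occurs at $M(H)^2=2(1+1/\mu)$, so our solutions exist at a small fraction of the critical field. By part (ii), no continuous evolution which does not increase the energy can flatten them, even after a disturbance of energy $c_0$.

Stability is meant in this energetic sense; we do not study the equations of motion. The constant $\mu_\star$ is not explicit, and the theorem makes no claim about the moderate permeabilities used in \cite{RB}. Nor do we assert that the core of the surface is axisymmetric or a graph. We expect it to be branched when $\mu$ is very large.

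The proof has three parts. In Section \ref{reduction} we replace the bulk of the ferrofluid by a rigid plane from which flux tubes grow. In Section \ref{roots}, the heart of the paper, we show that the roots of the tubes in an almost minimising state are uniformly separated and carry a flux which is bounded below. In Section \ref{pinning} we minimise the energy with a small penalty on the number of roots. This number is locally constant, so the penalty exerts no force. Each of these sections opens with an informal account of its argument. Standard facts about sets of finite perimeter are taken from Ambrosio, Fusco \& Pallara \cite{AFP}.

\section{The ferrohydrostatic problem}\label{problem}

We split vectors into horizontal and vertical parts as $b=(b_\parallel,b_3)$, and denote the outer normal to $\Omega$ by $n$. Set $B=H+M(H)$, write the magnetic field as $B\ez+\nabla u$, and define
$$\Pi(p)=\int_H^{|B\ez+p|}M(s)\dd s-\tfrac12M(H)^2,\qquad F_\Omega(p)=\tfrac12|p|^2+1_\Omega\Pi(p).$$
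The magnetisation is $\mathbf M=1_\Omega\nabla\Pi(\nabla u)$, and the ferrohydrostatic equations (see \cite[\S2]{GLS}) are
\begin{align}
\nabla\cdot(\nabla u+\mathbf M)&=0&&\text{in }\R^3,\label{Maxwell}\\
\nabla\cdot n+z&=\Pi(\nabla u)+\tfrac12(\mathbf M\cdot n)^2&&\text{on }\partial\Omega.\label{Young}
\end{align}
Equation \eqref{Maxwell} is understood weakly and includes the magnetic interface conditions; the traces in \eqref{Young} are taken from inside $\Omega$. These are the Euler--Lagrange equations of $\JJ=P+G-\MM$, where
$$P(\Omega)=\int_{\partial^*\Omega}(1-n_3)\dd\HH^2,\qquad G(\Omega)=\int_{\Omega\triangle\Omega_0}|z|,\qquad \MM(\Omega)=\inf_{u\in H^1_{\mathrm{loc}}}\int F_\Omega(\nabla u).$$
For a graph, $P=\int(\sqrt{1+|\nabla\eta|^2}-1)$ and $G=\frac12\int\eta^2$. A set of locally finite perimeter is admissible if $P$, $G$ and $\MM$ are finite.

The Hessian of $F_\Omega$ lies between $I$ and $\mu I$, and its minimum value $0$ is attained at $-M(H)1_\Omega\ez$. Its Legendre transform is therefore
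$$F^*_\Omega(b)=V_\Omega(b)-M(H)1_\Omega b_3,\qquad \frac{|b|^2}{2\mu}\le V_\Omega(b)\le\frac{|b|^2}2,$$
with $V_\Omega=\frac12|b|^2$ outside $\Omega$. When $\MM(\Omega)$ is finite, the competing gradients form an affine space modelled on the $L^2$ gradients. The minimiser $u$ thus exists, and is characterised by the fact that the \emph{flux} $b=\nabla F_\Omega(\nabla u)\in L^2$ is solenoidal.

\begin{lemma}\label{dual}
Suppose that $\MM(\Omega)$ and $|\Omega'\triangle\Omega|$ are finite. Then $\MM(\Omega)-\MM(\Omega')$ is the minimum of
$$D(\Omega,\Omega';\beta)=\int\big\{F^*_{\Omega'}(b+\beta)-F^*_\Omega(b)-\nabla u\cdot\beta\big\}$$
over solenoidal $\beta\in L^2$. It is attained at $b'-b$, where $b'$ is the flux of $\Omega'$, and
$\|b'-b\|_2^2\le C_{\mu,H}\int_{\Omega\triangle\Omega'}(1+|b|^2)$.
\end{lemma}
\noindent{\bf Proof.} The potential $u$ is a competitor for $\Omega'$, so a minimiser $u'$ exists and $\nabla(u'-u)\in L^2$. By Fenchel's inequality the integrand is at least
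$$(b+\beta)\cdot\nabla(u'-u)+F_\Omega(\nabla u)-F_{\Omega'}(\nabla u'),$$
with equality when $b+\beta=b'$, and the first term has zero integral. The identity $\int(b'-b)\cdot\nabla(u'-u)=0$ and uniform convexity give $\|\nabla(u'-u)\|_2\le\|\nabla F_{\Omega'}(\nabla u)-\nabla F_\Omega(\nabla u)\|_2$, which implies the estimate.\qed\medskip

We now measure lengths in units of $\mu^{1/4}$ and fields in units of $\mu^{-3/8}$, retain the names of all quantities, and put
$$\eps=\mu^{-1/2},\qquad h=\mu^{3/8}M(H).$$
A \emph{full configuration} is a pair $w=(\Omega,b)$, where $\Omega$ has locally finite perimeter, $\Omega\triangle\Omega_0$ is bounded and $b\in L^2(\R^3)$ is any solenoidal field. Its \emph{size} $\EE$ and \emph{work} $W$ are
$$\EE(w)=\frac P\eps+\frac G{\eps^2}+\frac{\eps^2}2\int_\Omega|b|^2+\frac12\int_{\Omega^{\mathrm c}}|b|^2,\qquad W(w)=\int(1_\Omega-1_{\Omega_0})b_3 .$$
Lemma \ref{dual}, with base point $\Omega_0$, shows that
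\begin{equation}\label{joint}
\JJ(\Omega)=\min_b\,(E_h+\RR)(\Omega,b),\qquad E_h=\EE-hW,\qquad\RR=\int_\Omega\big(V_\Omega(b)-\tfrac12\eps^2|b|^2\big)\ge0 .
\end{equation}
The term $\RR$ vanishes for the linear law and plays no role before Section \ref{limit}.

\section{Reduction to a half-space}\label{reduction}

\subsection{Flux tubes above a rigid plane}

As $\eps\to0$ with $\EE$ bounded, the surface of the bulk becomes flat and flux passes through the bulk at no cost. The fluid above it is confined to a set of volume $O(\eps^2)$ away from the plane $\{z=0\}$. We therefore introduce a simpler model.

A \emph{half configuration} $v=(S,b)$ consists of a bounded set $S\subset\{z>0\}$ of finite perimeter and a solenoidal field $b\in L^2(\{z>0\})$, with no boundary condition. We write $m=1_Sb$ and $a=b-m$ for the flux in the ferrofluid and in the air, and define measures on the open half-space by
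$$\nu=\eps^{-2}1_S\dd X,\qquad e^0=\eps^{-1}\Per(S;\cdot)+\tfrac12(\eps^2|m|^2+|a|^2)\dd X,\qquad e=e^0+z\nu .$$
Set $\EE(v)=e(\{z>0\})$, $W(v)=\int m_3$ and $E_h=\EE-hW$. Note that
\begin{equation}\label{high}
|m|\dd X\le(2z)^{-1/2}e .
\end{equation}
If $v'$ and $v$ agree outside a bounded set, then $b'-b$ has zero flux through horizontal planes, so that
\begin{equation}\label{balance}
\int(m_3'-m_3)\dd x=-\int(a_3'-a_3)\dd x\quad\text{for almost every }z.
\end{equation}

A low tube with circular cross-section of area $\eps^2A$ and flux $\theta$ has size
$$\CC(A,\theta)=2\sqrt{\pi A}+\frac{\theta^2}{2A}$$
per unit length (with $0/0=0$). The minimum over $A$ is $f(\theta)=3(\pi\theta^2/2)^{1/3}$, and it is attained only at $\alpha(\theta)=(\theta^4/4\pi)^{1/3}$.

We call a sequence of configurations \emph{bounded} if $\eps\to0$ and $\EE$ is bounded along it.

\begin{theorem}\label{transfer}
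\begin{itemize}
\item[(i)] A bounded sequence of full configurations can be converted into a sequence of half configurations, and conversely, in such a way that $\EE$ increases by at most $o(1)$, $W$ changes by $o(1)$, and in $\{z>0\}$ the new configuration is a downward translate of the old by $o(1)$.
\item[(ii)] There are absolute constants $h_\pm>0$ such that $h_-|W|\le\EE+o(1)$ along every bounded sequence, while $\limsup E_{h_+/2}<0$ along a bounded family defined for all small $\eps$.
\end{itemize}
\end{theorem}

\subsection{Proof of the reduction}

The first lemma shows that little work is done in a thin layer above the plane.

\begin{lemma}\label{cover}
Let $v$ be a half configuration with $\eps$ sufficiently small, and let $g$ be a Lipschitz function with $g|_{z=0}=0$ and $|\nabla g|\le1_{\{z<\delta\}}$. Then
\begin{equation}\label{cover1}
\Big|\int m\cdot\nabla g\Big|\le C\delta^{1/2}e^0(\{z>0\}).
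\end{equation}
If $|S|\le10^{-2}\delta^3$, then also
\begin{equation}\label{cover2}
\Big|\int m\cdot\nabla g\Big|\le C\int_{\{z<21\delta\}}\Big(\delta+\frac{e^0(B_{40\delta}(X))}\delta\Big)^{1/2}\dd e^0(X).
\end{equation}
\end{lemma}
\noindent{\bf Proof.} Extend $S$ and $b_3$ evenly and $b_\parallel$ and $g$ oddly to $\R^3$; note that $|g|\le\delta$. Put $\rho=\infty$ for \eqref{cover1} and $\rho=\delta$ for \eqref{cover2}.

Let $X$ be a density point of $S$ with $|z|<\delta$. There is a largest $r'\le\rho$ with $|S\cap B_{2r'}(X)|=10^{-2}|B_{2r'}|$, and the relative isoperimetric inequality gives $e^0(B_{2r'}(X))\ge r'^2$. Let $r(X)\ge r'$ be the largest $r\le\rho$ with $e^0(\bar B_{2r}(X))\ge r^2$. By Vitali's lemma there are disjoint balls $\bar B_{2r_j}(X_j)$ of this kind, with $r_1\ge r_2\ge\dots$, such that the balls $B_{10r_j}(X_j)$ cover all the points $X$. Write $e_j=e^0(B_{20r_j}(X_j))\ge r_j^2$.

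By slicing, choose a ball $B^j$ about $X_j$ with radius in $(10r_j,20r_j)$ such that $S$ occupies at most half of $\partial B^j$ and
$$\eps^{-1}\HH^1(\partial^*S\cap\partial B^j)+\int_{\partial B^j}(\eps^2|m|^2+|a|^2)\le Ce_j/r_j .$$
The isoperimetric inequality on the sphere and the Cauchy--Schwarz inequality give $\int_{\partial B^j}|b|\le C(e_j/r_j)^{3/2}$. Moreover $\int_{B^j}|a||\nabla g|\le C\delta^{1/2}e_j$.

Apply the divergence theorem to $(g-g(X_j))b$ on $B^j\setminus\bigcup_{i<j}B^i$, which is justified for almost all radii by mollifying $b$. Almost every point of $\partial B^i$ borders at most two of these sets, and their indices are at least $i$. Hence
$$\Big|\int m\cdot\nabla g\Big|\le C\sum_j\big\{\delta^{1/2}e_j+\min(r_j,\delta)(e_j/r_j)^{3/2}\big\}.$$
If $10r_j\le\rho$, then $e_j\le100r_j^2$ by maximality, and the $j$th term is at most $C\delta^{1/2}e^0(\bar B_{2r_j}(X_j))$. This proves \eqref{cover1}. For $\rho=\delta$ the remaining balls have radii comparable to $\delta$, and hence bounded overlap, which proves \eqref{cover2}.\qed\medskip

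Next we construct tubes. Let $\varrho(X)=\pi^{-2}(1-|X|^2)^{-1/2}$ in the unit ball, $\varrho=0$ elsewhere, and $\varrho_s=s^{-3}\varrho(\cdot/s)$. This density has unit mass, and its integral along any line through the ball is $1/\pi$.

A \emph{wire} with flux $\theta$ and radius $s$ is the convolution of $\theta\varrho_s$ with the unit tangent measure of a segment $[X_0,X_1]$. It is supported within distance $s$ of the segment, is bounded by $|\theta|/\pi s^2$, and has divergence $\theta\varrho_s(\cdot-X_0)-\theta\varrho_s(\cdot-X_1)$. A \emph{joint} is the radial field with divergence $\theta(\varrho_s-\varrho_{s'})$, where $s\le s'$. It is supported in $\bar B_{s'}$ and its squared $L^2$ norm is at most $C\theta^2/s$.

\begin{lemma}\label{tree}
Let $q\subset\R^3$ be a square with side $r$ and centre $X_q$, let $g\in L^2(q)$ and put $\theta=\int_qg$. Suppose that either
\begin{itemize}
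\item[(a)] $g$ is constant and $0<s\le r$, in which case put $K_1=s$, $K_2=\theta^2/s^2$; or
\item[(b)] $g=0$ outside a set $\Sigma\subset q$ with $s^2:=|\Sigma|\le r^2/8$, in which case put $K_1=\Per(\Sigma;q)$, $K_2=\|g\|_2^2$.
\end{itemize}
There are a set $T$ within distance $Cs$ of $q$ and a field $j$ vanishing outside $T$ with
$$\nabla\cdot j=g\,\HH^2|_q-\theta\varrho_s(\cdot-X_q),\qquad\Per(T)\le CrK_1,\qquad|T|\le Crs^2,\qquad\|j\|_2^2\le CrK_2 .$$
\end{lemma}
\noindent{\bf Proof.} For a dyadic subsquare $p$ of generation $k$, with side $r_p$ and parent $\hat p$, put $\theta_p=\int_pg$. Set $s_p=2^{-4k/3}s$ in case (a) and $s_p=|\Sigma\cap p|^{1/2}$ in case (b). A wire and a joint provide a field $j_p$ with
$$\nabla\cdot j_p=\theta_p\varrho_{s_p}(\cdot-X_p)-\theta_p\varrho_{s_{\hat p}}(\cdot-X_{\hat p}),\qquad\|j_p\|_2^2\le Cr_p\theta_p^2/s_p^2$$
(take $j_p=0$ if $s_p=0$). It is carried by a set $T_p$ with $\Per(T_p)\le Cr_ps_{\hat p}$ and $|T_p|\le Cr_ps_{\hat p}^2$.

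The sets of one generation have bounded overlap. The sum of their fields therefore has squared norm at most $C2^{-k/3}rK_2$ in case (a) and $C2^{-k}rK_2$ in case (b). Thus $j=\sum j_p$ converges in $L^2$, and its divergence telescopes to the stated value. In case (a) we take $T=\bigcup T_p$ and sum geometric series.

In case (b), consider the maximal squares $p_0$ with $s_{p_0}^2>r_{p_0}^2/8$. Replace the sets $T_p$ with $\hat p\subset p_0$ by the ball $B_{2r_{p_0}}(X_{p_0})$, which contains them. The set $\Sigma$ occupies at most half of each $p_0$, and of each square not contained in any $p_0$. For these squares $s_p\le C\Per(\Sigma;p)$, and the estimates follow by summing over generations.\qed\medskip

\noindent{\bf Proof of Theorem \ref{transfer}.} In the two conversions, constants may depend upon the bound for $\EE$. We fix $\delta'>0$, choose a level $\delta\in(\delta',2\delta')$, and let $\delta'\to0$ slowly at the end.

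\emph{From full to half configurations.} Choose $\delta$ so that the slice of $\Omega$ at this level has area at most $G/\delta'^2=O(\eps^2)$. Let $v$ be the part of $w$ above it, translated down by $\delta$. The perimeter of this part exceeds its contribution to $P$ by the area of the slice, so $\EE(v)\le\EE(w)+o(1)$. It remains to estimate
$$W(w)-W(v)=\int_{\{z<\delta\}}(1_\Omega-1_{\Omega_0})b_3.$$

Put $\eta(x)=\int(1_\Omega-1_{\Omega_0})\dd z$, and let $\varpi$ be the projection of $(1-n_3)\HH^2|_{\partial^*\Omega}$ onto $\R^2$. Since $n_3\HH^2$ projects to $\mathrm dx$ and $-n_\parallel\HH^2$ to $D\eta$, we have $|(D\eta,\mathrm dx)|\le\mathrm dx+\varpi$. Let $Z$ be the bounded set of points $x$ at which the maximal function of $\varpi$ exceeds $1$, or the vertical section of $\Omega$ is not a half-line. Then $|Z|\le CP$.

By Lipschitz truncation \cite[Theorem 5.34]{AFP}, $\eta$ agrees almost everywhere outside $Z$ with a $C$-Lipschitz function $\bar\eta$. It satisfies $\int|\nabla\bar\eta|^2\le CP$ and $\int_{Z^{\mathrm c}}\bar\eta^2\le2G$, so that $\bar\eta\to0$ in $L^\infty\cap H^1$. The sets
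$$S_+=\Omega\cap\{z>\bar\eta\},\qquad S_-=\{z<\bar\eta\}\setminus\Omega$$
lie in $Z\times\R$. Hence $\Per(S_+;\{z>\bar\eta\})\le P+|Z|\le C\eps$ and $|S_-|\le2|Z|+G\to0$.

Define $\phi=0$ for $z\le\bar\eta$ and $\phi=\delta$ for $z\ge\delta$, with $\phi$ affine in $z$ in between. Let $\phi_0$ be the same function for $\bar\eta=0$. Since $\int b\cdot\nabla(\phi-\phi_0)=0$, we find that
$$W(w)-W(v)=\int_{S_+}b\cdot\nabla\phi+\int_{\Omega^{\mathrm c}\cap\{z<\delta\}}b\cdot(\nabla\phi-\ez).$$
The second term is at most $C_{\delta'}(|S_-|^{1/2}+\|\bar\eta\|_{H^1})=o(1)$. For the first, straighten the graph by the bi-Lipschitz shear $z\mapsto z-\bar\eta(x)$, transform $b$ as a flux, and apply \eqref{cover1}. This gives the bound $C\delta^{1/2}$.

\emph{From half to full configurations.} Choose $\delta$ with $\int_{\{z=\delta\}}(\eps^2|m|^2+|a|^2)\le C/\delta'$. Translate down by $\delta$, fill $\{z<0\}$ with ferrofluid, and extend $b$ there as a harmonic gradient with the same normal trace. By \eqref{cover1} the work changes by at most $C\delta^{1/2}$. The only new contribution to the size is
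$$\tfrac12\eps^2\int|k|^{-1}|\hat b_3(k,\delta)|^2\dd k,$$
where the hat denotes the Fourier transform in $x$.

Almost every horizontal slice of $S$ has area at most $\Per(S;\{z>0\})\le C\eps$. The embedding $L^{4/3}\subset\dot H^{-1/2}$ therefore bounds the integral over $|k|>1$ by $C(1+\eps^{-3/2})/\delta'$. For $|k|<1$ we use $\partial_z\hat b_3=-\mathrm ik\cdot\hat b_\parallel$ to bound it by
$$\int_\delta^\infty\!\!\int_{|k|<1}|\hat b|^2\dd k\dd z\le C\|a\|_2^2+C\int\|m(\cdot,z)\|_1^2\dd z\le C/\eps .$$
The new contribution is thus $o(1)$, and (i) is proved.

By (i) it suffices to prove (ii) for half configurations. The inequality follows from \eqref{cover1} with $g=\min(z,1)$ and from \eqref{high}. For the example, carry unit flux through a vertical wire of radius $\eps$ from below the plane to height $1$. Spread it over a horizontal unit square using Lemma \ref{tree}(a), and return it vertically through the air. Then $\EE\le C$ and $W=-\int a_3\to1$.\qed

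\section{Counting the roots}\label{roots}

\subsection{A discrete invariant}

Two tubes which leave the plane close together should merge, because $f$ is strictly subadditive. A very weak tube should pass its flux to the air, because $f'(0+)=\infty$. To turn these observations into proofs we need a stretch of parallel tubes on which to operate, and we know nothing about the geometry of $S$.

We create such a stretch by lifting the configuration through a distance $t$ and inserting a cylinder over one of its slices. The first-order cost of lifting vanishes, since the configuration could also be sunk into the plane. It follows that no operation on the cylinder can gain more than $O(t^2)$. This settles the merging. The removal of a weak tube gains an amount of exactly this order, and we complete the argument with a logarithmic cut-off. (Opposite displacements are used in a related way by Savin \& Valdinoci \cite{SV}.)

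From now on $0<h\le h_+$, and $C$ denotes an absolute constant. We write $Q_R(x)=(x+(-R,R)^2)\times[0,R)$, $Q_R=Q_R(0)$, and $D_r(x)$ for a horizontal disc.

\begin{definition}
Let $0<\lambda\le1$. A half configuration $v$ is \underline{$\lambda$-minimal} if $\eps(1+\EE(v))^3\le\lambda$ and
$$E_h(v')\ge E_h(v)-\lambda R^2$$
whenever $R\ge1$, $v'$ agrees with $v$ outside some $Q_R(x)$, and $\EE(v')\le\EE(v)+1/\lambda$.
\end{definition}

Fix $\varphi_0\in C_0^\infty(D_1)$ with $0\le\varphi_0\le1=\varphi_0(0)$, and a smooth probability density $\omega_0$ supported in $(1,2)$. Given $\theta_0,d\in(0,1)$, define for full and half configurations
$$\Theta(x)=\frac1{\theta_0d}\int\varphi_0\Big(\frac{x'-x}d\Big)\,\omega_0\Big(\frac zd\Big)\,b_3(x',z)\dd x'\dd z .$$
Let $N_s$ be the largest number of points of $\{|\Theta|\ge s\}$ with mutual distances at least $5d$, and let $N$ be the mean of $N_s$ over $s\in[0.4,0.6]$. Finally, let $v^\delta$ be the part of $v$ above height $\delta$, translated down by $\delta$.

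\begin{theorem}\label{count}
There are absolute constants $\theta_0,d,\lambda,\kappa_0,c_1,C_1>0$ such that every $\lambda$-minimal $v$ has the following properties.
\begin{itemize}
\item[(i)] $N_s$ is independent of $s\in[0.2,0.8]$.
\item[(ii)] If $|\Theta(x)|\ge0.2$, then $\nu(D_d(x)\times(d,2d))\ge c_1$.
\item[(iii)] If $E_h(v)\le0$, $\eta\ge0$ and $E_h(v^\delta)\ge-\kappa_0\EE(v)-\eta$ for all $\delta>0$, then $\EE(v)\le C_1(N+\eta)$.
\end{itemize}
\end{theorem}

\subsection{A local bound for the size}

The constants must not depend upon the total size. We therefore descend from large to small scales, a strategy used for other pattern-forming energies by Conti \cite{Co} and Alberti, Choksi \& Otto \cite{ACO}.

\begin{lemma}\label{local}
A $\lambda$-minimal configuration satisfies $e(Q_R(x))\le CR^{5/2}$ for all $x$ and $R\ge1$.
\end{lemma}
\noindent{\bf Proof.} The inequality $e(Q_R)\le R^{5/2}$ holds for very large $R$. It suffices to show that it passes from $R$ to $\vartheta R$ for $R\ge R_0$, where $\vartheta$ and $R_0$ are absolute. Consider therefore any sequence of such configurations with $e(Q_R)\le R^{5/2}$ and $R\to\infty$. We prove that $\limsup R^{-5/2}e(Q_{\vartheta R})\le C\vartheta^3$ for small $\vartheta$.

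Let $\Gamma$ be the union of the five faces of $Q_\rho$ in $\{z>0\}$, with outer normal $\mathbf n$. Divide it into squares $q$ of side $r=\rho/\lceil\rho^{1/4}\rceil$, and put $\Sigma=S\cap\Gamma$ and
$$c(q)=\eps^{-1}\Per(\Sigma;q)+\int_{\Sigma\cap q}(\eps^{-2}z+\tfrac12\eps^2|m|^2).$$
Since $|S|\le C(\eps\EE)^{3/2}\le C\eps$, slicing gives $\rho\in(R/4,R/2)$ with $|\Sigma|\le C\eps$ and $\sum c(q)+\int_\Gamma|a|^2\le CR^{3/2}$.

Delete $S$ and $b$ in $Q_\rho$, and restore the solenoidal condition as follows.
\begin{itemize}
\item If $q$ does not touch the plane, use both cases of Lemma \ref{tree}, with the same $s$, to replace $m\cdot\mathbf n$ by its mean over $q$.
\item If $q$ touches the plane, add the oblique cylinder over $\Sigma\cap q$ in the direction $-(\mathbf n+\ez)$. Give it the field $(m\cdot\mathbf n)(\mathbf n+\ez)$, constant along its generators.
\item In $Q_\rho$ add $\nabla\psi$, where $\psi$ is harmonic, $\psi|_{z=0}=0$ and $\partial_{\mathbf n}\psi=g$ on $\Gamma$. Here $g$ is the sum of $a\cdot\mathbf n$ and the means just introduced.
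\end{itemize}
The trees and cylinders have size at most $Cr\sum c(q)\le CR^{9/4}$; for the cylinders we use $\Per(\Sigma\cap q)\le C\Per(\Sigma;q)$. By \eqref{high}, $\|g-a\cdot\mathbf n\|^2_{L^2(\Gamma)}\le r^{-3}\sum c(q)^2\le CR^{3/4}$, and so $\|\nabla\psi\|_2^2\le CR^{5/2}$.

To estimate the change in $W$, use \eqref{balance} below height $R^{1/4}$ and \eqref{high} above it. The result is $O(R^{19/8})$. Either the competitor has larger size than $v$, or minimality applies to it, and in both cases
\begin{equation}\label{harm}
e(Q_\rho)\le\tfrac12\|\nabla\psi\|_2^2+o(R^{5/2}).
\end{equation}

Rescale $Q_\rho$ to $Q_1$ and multiply all fields by $\rho^{1/4}$. Along a subsequence $a\rightharpoonup\tilde a$ and $g\rightharpoonup\tilde g$ in $L^2$. Then $\nabla\psi\to\nabla\tilde\psi$ strongly, because the trace map is compact. By \eqref{high}, $m\to0$ in $L^1$ away from the plane, both in $Q_1$ and on $\Gamma$. Thus $\int\tilde a\cdot\nabla\chi=\int_\Gamma\tilde g\chi$ for smooth $\chi$ vanishing near the plane, so that $\nabla\tilde\psi$ is an orthogonal projection of $\tilde a$.

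Inequality \eqref{harm} and lower semicontinuity now force $\tilde a=\nabla\tilde\psi$, and the rescaled measures $\rho^{-5/2}e$ converge to $\frac12|\nabla\tilde\psi|^2\dd X$. The claim follows from the interior gradient estimate for the odd harmonic extension of $\tilde\psi$.\qed

\subsection{Sinking and lifting}

Until the end of Lemma \ref{gap} we study a sequence $v_n$ of $\lambda_n$-minimal configurations with $\lambda_n\to0$; the parameter $h$ may vary with $n$. After passing to a subsequence, Lemma \ref{local} yields weak-$*$ limits $e$, $\tau$ on $\{z\ge0\}$ and $\nu$ on $\{z>0\}$ of $e_n$, $\tau_n$ and $\nu_n$. Here the \emph{tilt} $\tau_n$ and the \emph{shear} $T_n$ are the measures
$$\eps^{-1}n_3^2\Per(S;\cdot)+k|b_\parallel|^2\dd X,\qquad-\eps^{-1}n_3n_\parallel\Per(S;\cdot)+kb_3b_\parallel\dd X$$
associated with $v_n$, where $k=\eps^2$ in $S$ and $k=1$ elsewhere. They satisfy $\tau_n\le2e_n$ and $|T_n|(U)^2\le2e_n(U)\tau_n(U)$. We omit the index from $\eps$, $S$, $b$, $m$ and $a$.

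Consider a deformation $(x,z)\mapsto(x,z+\xi)$ with $|\nabla\xi|\le\frac12$. It multiplies the area element by
$$|(1+\xi_z)n-n_3\nabla\xi|\le1+\xi_z-n_3\,n\cdot\nabla\xi+n_3^2|\nabla\xi|^2,$$
and takes $b$ to the solenoidal field $(b+(b\cdot\nabla\xi)\ez)/(1+\xi_z)$. By \eqref{balance}, changes in $E_h$ can be computed from $\EE+h\int a_3$. Expanding, we find that the deformation of a region $U$ increases its contribution to this quantity by at most
\begin{equation}\label{deform}
\int_U\ell_n(\xi)+\int_U\xi\xi_z\dd\nu_n+C\int_U|\nabla\xi|^2\dd\tau_n,
\end{equation}
where
$$\ell_n(\xi)=\xi_z(e_n-\tau_n)+\nabla_x\xi\cdot T_n+\xi\nu_n+h\,a\cdot\nabla\xi\dd X .$$
It is essential that the last term of \eqref{deform} contains only the tilt.

If $\xi$ vanishes on the plane, then $|\xi\xi_z|\nu_n\le\|\nabla\xi\|_\infty^2e_n$. Using the competitors $\pm t\xi$ and letting $t\to0$ after $n\to\infty$, we obtain
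\begin{equation}\label{stat}
\int\ell_n(\xi)\to0,
\end{equation}
uniformly over such smooth $\xi$ with uniformly bounded supports and gradients.

\begin{lemma}[Sinking]\label{sink}
For all $x$ and small $t$ one has $\nu(Q_1(x))\le C$ and
$$e(Q_1(x)\cap\{z\le t\})\le Ct,\qquad\tau(Q_1(x)\cap\{z\le t\})\le Ct^2+t\,\nu(Q_2(x)\cap\{z\le t\}).$$
\end{lemma}
\noindent{\bf Proof.} Let $\zeta$ be a cut-off function for $Q_1(x)$ in $Q_2(x)$ with $\zeta_z\le0$. Discard the layer $L=\{z\le t\zeta\}$, and deform its complement $U$ onto the half-space with $\xi=-t\zeta$. Minimality and \eqref{deform} give
\begin{equation}\label{sunk}
e_n(L)+h\int_La_3\le\int_U\ell_n(-t\zeta)+Ct^2+o(1).
\end{equation}
The right-hand side is at most $-t\int_U\zeta\dd\nu_n+Ct+o(1)$, and $|\int_La_3|\le C(te_n(L))^{1/2}$. The bounds for $e$ and $\nu$ follow.

For all but countably many $t$ the surface $\{z=t\zeta>0\}$ is null for every $e_n$. By approximation, \eqref{stat} then holds for $\xi=-\min(z,t\zeta)$, and it reads
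$$\int_U\ell_n(-t\zeta)=(e_n-\tau_n)(L)+\int_Lz\dd\nu_n+h\int_La_3+o(1).$$
Substitution into \eqref{sunk} gives $\tau_n(L)\le\int_Lz\dd\nu_n+Ct^2+o(1)$. We can pass to the limit because $z\nu_n\le e_n$ and $e(\{z=0\})=0$. The exceptional values of $t$ are reached from above.\qed\medskip

For almost every $y$, the slice $\Sigma$ of $S$ at height $y$ defines measures on $\R^2$ by
$$A_n^y=\eps^{-2}1_\Sigma\dd x,\qquad c_n^y=\eps^{-1}\Per(\Sigma;\cdot)+yA_n^y+\tfrac12\eps^2m_3^2\dd x,$$
and $(c_n^z+\frac12a_3^2\dd x)\dd z\le e_n$.

Let $\zeta\ge0$ be smooth with $t|\nabla\zeta|\le\frac12$. We \emph{lift} $v_n$ by leaving $\{z<y\}$ unchanged and deforming $\{z>y\}$ with $\xi=t\zeta$. The gap is filled with the vertical cylinder over $\Sigma$ and the field $b_3(x,y)\ez$. The traces of the set and of the normal flux match, and $E_h$ increases by at most
\begin{equation}\label{lifted}
t\FF_n(\zeta,y)+t^2\Big\{\tfrac12\int\zeta^2\dd A_n^y+\int_{\{z>y\}}\zeta\zeta_z\dd\nu_n+C\int|\nabla\zeta|^2\dd\tau_n\Big\},
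\end{equation}
where
$$\FF_n(\zeta,y)=\int_{\{z>y\}}\ell_n(\zeta)+\int_{\{z=y\}}\zeta\,\big(\mathrm dc_n^y+(\tfrac12a_3^2+ha_3)\dd x\big).$$

\begin{lemma}[Lifting]\label{lift}
Along a subsequence there are levels $y_n\to0$ with the following properties.
\begin{itemize}
\item[(i)] On $(-6,6)^2$ the measures $c_n^{y_n}$, $A_n^{y_n}$ and $m_3(\cdot,y_n)\dd x$ converge to measures $c$, $A$ and $\sigma$ of mass at most $C$, and $\|a_3(\cdot,y_n)\|_2\le C$. Moreover $\nu_n|_{\{z>y_n\}}\to\nu$ on $Q_6$.
\item[(ii)] If $0\le\zeta\le1$ is smooth and supported in $Q_4$, then $\FF_n(\zeta,y_n)\to0$.
\item[(iii)] Lift $v_n$ at $y_n$ with such a $\zeta$. Suppose that, along a subsequence, a further alteration in $Q_4$ with bounded change of size lowers $E_h$ by at least $\mathcal G-o(1)$. Then
$$\mathcal G\le t^2\QQ(\zeta),\qquad\QQ(\zeta)=\tfrac12\int\zeta(x,0)^2\dd A+\int\zeta\zeta_z\dd\nu+C\int|\nabla\zeta|^2\dd\tau .$$
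In particular $\QQ(\zeta)\ge0$.
\end{itemize}
\end{lemma}
\noindent{\bf Proof.} Let $\zeta^0$ be a cut-off function for $Q_4$ in $Q_5$. Let $\omega(z)$ increase smoothly from $0$ to $1$ across $(\delta,2\delta)$ with $\omega'\le3/\delta$. Then
$$\int\omega'(y)\FF_n(\zeta^0,y)\dd y\le\int\ell_n(\omega\zeta^0)+\int\omega'\zeta^0\dd\tau_n .$$
By \eqref{stat} the right-hand side is at most $3\delta^{-1}\tau(Q_5\cap\{z\le2\delta\})+o(1)$, uniformly in $\omega$. The first term tends to zero with $\delta$ by Lemma \ref{sink}, since $\nu$ is a finite measure on $Q_7\cap\{0<z<1\}$.

The same lemma shows that $c_n^y+a_3^2\dd x$ has mass at most $C$ on $(-7,7)^2$ for at least half of the levels $y\in(\delta,2\delta)$. Let $\omega'$ approximate the uniform density on these levels, and let $\delta\to0$ slowly. We obtain such levels $y_n$ with $\FF_n(\zeta^0,y_n)\le o(1)$, $\eps/y_n\to0$ and $\nu_n|_{\{z>y_n\}}\to\nu$.

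For smooth $0\le\varphi\le1$, the sharp Sobolev inequality in $BV(\R^2)$, applied to $\varphi1_\Sigma$, and the Cauchy--Schwarz inequality give
\begin{equation}\label{iso}
\CC\Big(\int\varphi^2\dd A_n^y,\int\varphi\,m_3(x,y)\dd x\Big)\le c_n^y(\operatorname{supp}\varphi)+\eps\int|\nabla\varphi|\dd A_n^y .
\end{equation}
At $y_n$ the last term is $O(\eps/y_n)$, and (i) follows.

The bracket in \eqref{lifted} is now bounded. Minimality therefore gives $\liminf\FF_n(\zeta,y_n)\ge0$ for every $\zeta\ge0$ supported in $Q_5$. Applying this to $\zeta$ and $\zeta^0-\zeta$ proves (ii). Part (iii) follows from (ii), \eqref{lifted} and minimality.\qed

\begin{lemma}\label{tilt}
For all $x$ and small $r$ one has $\nu(Q_1(x)\cap\{z\le r\})\le Cr$ and $\tau(Q_1(x)\cap\{z\le r\})\le Cr^2$.
\end{lemma}
\noindent{\bf Proof.} Denote the suprema over $x$ by $\bar\nu(r)$ and $\bar\tau(r)$. Lemma \ref{sink} gives $\bar\nu\le C$ and $\bar\tau(r)\le Cr^2+Cr\bar\nu(r)$.

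Lemma \ref{lift} can be applied about any centre. Take $\zeta$ to be the cut-off function of Lemma \ref{sink} multiplied by $\psi(z)$, where $\psi(0)=1$, $-\gamma/r\le\psi'\le0$, $\psi'=-\gamma/r$ on $[0,r]$ and $\psi'=0$ beyond $2r$. For small $\gamma$, the inequality $\QQ(\zeta)\ge0$ yields
$$\bar\nu(r)\le\frac{Cr}\gamma+\frac{C\gamma}r\bar\tau(2r)\le\frac{Cr}\gamma+C\gamma\bar\nu(2r).$$
Choose $C\gamma\le\frac14$ and iterate.\qed

\subsection{The roots}

Letting $\varphi$ decrease to the characteristic function of a compact set $K$ in the limit of \eqref{iso}, we find that
\begin{equation}\label{isolim}
f(\sigma(K))\le\CC(A(K),\sigma(K))\le c(K).
\end{equation}
Thus $|\sigma(K)|\le Cc(K)^{3/2}$. Differentiating $\sigma$ with respect to $c$ shows that $\sigma$ is purely atomic. We call its atoms \emph{roots} and their weights \emph{fluxes}.

\begin{lemma}\label{merge}
Let $q\subset(-1,1)^2$ be a closed square with small side $r$, and let $\theta_1$ be the flux of largest modulus in $q$ (zero if there is no root). Then
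$$\limsup\int_qa_3(x,y_n)^2\dd x\le Cr,\qquad c(q)\le f(\theta_1)+Cr^{1/3}.$$
\end{lemma}
\noindent{\bf Proof.} Lift with a fixed cut-off function for $Q_2$. This inserts a cylinder of height $t$ over $(-2,2)^2$, and every gain is at most $Ct^2$. Let $J$ be the middle third of $(y_n,y_n+t)$.

Let $g$ be $a_3(\cdot,y_n)$ minus its mean over $q$. Solve $\nabla_x\cdot\mathbf p=g$ in $q$ with zero normal trace and $\|\mathbf p\|_2\le Cr\|g\|_2$. Over $q$ add the solenoidal field $(\omega'\mathbf p,-\omega g)$, where $\omega(z)$ is a cut-off function for $J$ in the cylinder. Since $|\Sigma\cap q|=O(\eps^2)$, the gain is at least $(t/6-Cr^2/t)\|g\|_2^2-o(1)$. Taking $t$ to be a large multiple of $r$ gives $\limsup\|g\|_2^2\le Cr$. Summation over concentric squares of sides $2^kr$ bounds the mean by $Cr^{-1/2}$, which proves the first estimate.

For almost every side $r$ one has $c(\partial q)=0$ and, along a subsequence, $\HH^1(\Sigma\cap\partial q)=o(\eps)$. Delete the ferrofluid and its flux $m$ from $q\times J$. At each end of $J$ collect this flux using Lemma \ref{tree}(b). Connect the two centres by joints and a wire with cross-section $\eps^2\alpha(\theta)$, where $\theta=\int_qm_3(x,y_n)\dd x$.

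The wire costs at most $\frac t3f(\theta)+Ct^2+o(1)$, the trees $Cr$ and the joints $o(1)$. Cross terms with the trees and joints are $o(1)$, since these lie in slabs of thickness $O(\eps)$ in which the other fields have size $O(\eps)$. The cross term between the wire and $a$, and the change in $\int a_3$, are also $o(1)$. Hence
$$\tfrac t3\big(c(q)-f(\sigma(q))\big)\le Cr+Ct^2,$$
and the choice $t=r^{1/2}$ gives $c(q)\le f(|\sigma|(q))+Cr^{1/2}$.

On the other hand, \eqref{isolim} gives $c(q)\ge\sum f(\theta_i)\ge f(1)|\theta_1|^{-1/3}|\sigma|(q)$ if $q$ contains roots with fluxes $\theta_i$. By Young's inequality it follows that $|\sigma|(q)\le|\theta_1|+Cr^{1/2}$. This proves the second estimate for almost every $r$, and the other values are reached from above.\qed

\begin{lemma}\label{above}
Let $x_1\in[-\frac34,\frac34]^2$ and let $r$ be small. Then
\begin{equation}\label{above1}
e\big(\bar D_r(x_1)\times[0,r]\big)\le r\big(c(\bar D_{2r}(x_1))+Cr^{1/2}\big).
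\end{equation}
If $\varphi\in C_0^\infty(D_r(x_1))$ satisfies $0\le\varphi\le1$ and $|\nabla\varphi|\le C/r$, then
\begin{equation}\label{above2}
\limsup\frac1r\int_{y_n}^r\Big\{\Big|\int\varphi\,m_3\dd x-\int\varphi\dd\sigma\Big|+\int\varphi|a|\dd x\Big\}\dd z\le Cr^{1/2}.
\end{equation}
\end{lemma}
\noindent{\bf Proof.} In $Q_{3r}(x_1)$ the masses of $e$, $\nu$ and $\tau$ are at most $Cr$, $Cr$ and $Cr^2$. Above $y_n$, those of $|T_n|$, $|b_\parallel|\dd X$ and $|a|\dd X$ are therefore at most $Cr^{3/2}$ in the limit.

Apply Lemma \ref{lift}(ii) to the product of a cut-off function for $D_r$ in $D_{2r}$ and a smooth approximation of $(1-z/r)_+$. Apart from the terms containing $\zeta_ze_n$ and $c_n^{y_n}$, everything is $O(r^{1/2})$, by the above bounds and Lemma \ref{merge}. This gives \eqref{above1}, the closed set being reached by decreasing $r$.

Estimate \eqref{above2} follows from the same bounds and the identity $\partial_z\int\varphi\,b_3\dd x=\int\nabla\varphi\cdot b_\parallel\dd x$.\qed

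\begin{lemma}\label{gap}
There are absolute constants $\theta_0,d_0>0$ such that the roots in $[-\frac12,\frac12]^2$ have fluxes of modulus at least $\theta_0$ and mutual distances at least $d_0$.
\end{lemma}
\noindent{\bf Proof.} The separation follows from the first assertion, \eqref{isolim} and Lemma \ref{merge}. Suppose that a root $x_0$ has small flux $\theta\ne0$.

\emph{A lower bound for $\QQ$.} Lift through $t$ with any $\zeta$ which is allowed in Lemma \ref{lift} and equals $1$ near $\bar D_t(x_0)\times\{0\}$. Delete and collect the flux in a square about $x_0$ as in Lemma \ref{merge}; the side of this square tends to zero after $n\to\infty$. This time we insert no wire. Instead we use Lemma \ref{tree}(a) with $s=\eps|\theta|^{2/3}$ to spread the flux over a square of side $r<t$ at each end of $J$, and send it vertically through the air in between.

The cross term with the existing air flux is controlled by Lemma \ref{merge}. The gain is thus at least
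$$\tfrac t3f(\theta)-Cr|\theta|^{2/3}-Ct\big(\theta^2r^{-2}+|\theta|r^{-1/2}\big).$$
Fix the ratio $r/t$ so that the second term is at most half the first, and put $t=L|\theta|^{2/3}$. The gain is then at least $(L/C-C/L-CL^{1/2})|\theta|^{4/3}$, which exceeds $|\theta|^{4/3}$ for a large absolute constant $L$. By Lemma \ref{lift}(iii),
\begin{equation}\label{lower}
\QQ(\zeta)\ge L^{-2}.
\end{equation}

\emph{A cut-off function with small $\QQ$.} Let $o_t(1)$ denote quantities tending to zero with $t$ at an absolute rate. Let $q$ be the square of side $t^{1/2}$ about $x_0$, and let $x_1$ be its strongest root, with flux $\theta_1$. By Lemma \ref{merge} and \eqref{isolim},
\begin{equation}\label{one}
c(q)\le f(\theta_1)+o_t(1),\qquad(c+A+|\sigma|)(q\setminus\{x_1\})=o_t(1),\qquad A(q)\le\alpha(\theta_1)+o_t(1).
\end{equation}

Fix a function $[X]$ on $\{z\ge0\}$ which is homogeneous of degree one, smooth and positive for $X\ne0$, nondecreasing in $z$, and equal to $z$ for $|x|\le2z$. Put $\zeta=\psi([(x-x_*,z)])$, where $\psi$ decreases from $1$ at $r_1$ to $0$ at $r_2$ with $|\psi'(s)|\le2/(s\log(r_2/r_1))$. We choose
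$$(x_*,r_1,r_2)=\begin{cases}(x_0,t^{7/8},t^{4/5})&\text{if }|x_1-x_0|\ge t^{3/4},\\(x_1,t^{2/3},t^{3/5})&\text{otherwise.}\end{cases}$$
In both cases \eqref{lower} applies and $\zeta_z\le0$. Summing over dyadic shells with Lemma \ref{tilt} gives $\int|\nabla\zeta|^2\dd\tau\le C/|\log t|$. In the first case $\zeta(x_1,0)=0$, so that $\QQ(\zeta)\le o_t(1)$.

In the second case we must show that the volume term in $\QQ$ cancels the area of the strong root. Let $r\le2r_2$, and take $\varphi$ as in Lemma \ref{above} with $\varphi(x_1)=1$. Put $\mathcal A_n(z)=\int\varphi^2\dd A_n^z$ and $\Phi_n(z)=\int\varphi\,m_3\dd x$. From \eqref{iso}, \eqref{above1}, \eqref{above2} and \eqref{one},
$$\limsup\frac1r\int_{y_n}^r\CC(\mathcal A_n,\Phi_n)\dd z\le f(\theta_1)+o_t(1),\qquad\limsup\frac1r\int_{y_n}^r|\Phi_n-\theta_1|\dd z=o_t(1).$$
Since $f(\Phi_n)\ge f(\theta_1)-f(\Phi_n-\theta_1)$, the nonnegative function $\CC(\mathcal A_n,\Phi_n)-f(\Phi_n)$ has mean $o_t(1)$. The minimiser $\alpha$ is unique and $|\theta_1|\le C$, so that
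$$\limsup\frac1r\int_{y_n}^r(\alpha(\theta_1)-\mathcal A_n)_+\dd z=o_t(1).$$
Now $\zeta=\psi(z)$ on $D_r(x_1)\times(r/2,r)$. Summing over dyadic values of $r$, we obtain
$$-\int\zeta\zeta_z\dd\nu\ge\alpha(\theta_1)\int\psi|\psi'|-o_t(1)\sum_rr\sup_{(r/2,r)}|\psi'|=\tfrac12\alpha(\theta_1)-o_t(1).$$
Together with \eqref{one}, this again gives $\QQ(\zeta)\le o_t(1)$. In either case \eqref{lower} is contradicted when $|\theta|$ is less than an absolute constant.\qed\medskip

\noindent{\bf Proof of Theorem \ref{count}.} Take $\theta_0$ from Lemma \ref{gap}. By \eqref{above2} with $r=2d$ we can fix a small $d<d_0/10$ such that, along every sequence considered above,
$$\limsup\Big|\Theta_n(x)-\frac1{\theta_0}\int\varphi_0\Big(\frac{x'-x}d\Big)\dd\sigma(x')\Big|\le0.1,\qquad|x|\le\tfrac14,$$
and the contribution of $a$ to $\Theta_n$ is at most $0.1$ in the limit. These estimates are uniform in $x$, because the $\Theta_n$ are uniformly Lipschitz by \eqref{high} and Lemma \ref{local}.

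For sufficiently small $\lambda$, every $\lambda$-minimal configuration has the following two properties at every point $x$. (Otherwise translate the offending points to the origin and let $\lambda\to0$.)
\begin{itemize}
\item[(a)] If $|\Theta(x)|\ge0.2$, then $|\Theta|\ge0.8$ somewhere in $\bar D_d(x)$, $|\Theta|<0.2$ at distances between $5d$ and $7d$ from $x$, and $m$ contributes at least $0.05$ to $|\Theta(x)|$. Indeed, in the limit there is a root in $D_d(x)$ and no other within $10d$ of it.
\item[(b)] If $|\Theta|<0.2$ on $D_d(x)$, then $e(\bar D_r(x)\times[0,r])\le Cr^{4/3}$ for all $r$ in a prescribed finite subset of $(0,d/4)$. Indeed, in the limit $D_d(x)$ contains no root, and Lemmas \ref{merge} and \ref{above} apply. Only $\lambda$ depends upon the finite set.
\end{itemize}
By (a), points of $\{|\Theta|\ge0.2\}$ which are $5d$ apart are $7d$ apart, and each is within $d$ of $\{|\Theta|\ge0.8\}$. This proves (i). Part (ii) follows from (a), Lemma \ref{local} and the Cauchy--Schwarz inequality.

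For (iii), put $I(\delta)=h|\int_{\{z<\delta\}}m_3|$ and $\Xi=N+\kappa_0\EE+\eta$. Computing $E_h(v)-E_h(v^\delta)$ gives
\begin{equation}\label{shift}
e(\{z\le\delta\})+\delta\,\nu(\{z>\delta\})\le I(\delta)+\Xi .
\end{equation}
The points to which (b) does not apply are covered by $N$ discs of radius $6d$. Since $|S|\le C\lambda$, we can use \eqref{cover2} with $g=\min(z,\delta)$. By (b) with $r=61\delta$ and Lemma \ref{local},
$$I(\delta)\le C\delta^{1/6}e(\{z\le21\delta\})+C_\delta N .$$
Alternate this estimate with \eqref{shift} at the levels $21^k\delta$, $k=0,\dots,6$. The result is $I(\delta)\le C\delta^{7/6}\EE+C_\delta\Xi$. Finally
$$\EE\le hW\le I(\delta)+\tfrac12\EE+h^2\nu(\{z>\delta\})\le\big(\tfrac12+C\delta^{1/6}\big)\EE+C_\delta\Xi .$$
We fix $\delta$ small, then $\lambda$, and then $\kappa_0$.\qed

\section{Pinning}\label{pinning}

\subsection{An energy well}

Just above the field at which negative energies first occur, little energy is gained per unit size. By Theorem \ref{count}(iii), little is therefore gained per root. A small charge for each root beyond a fixed number stops a minimiser from growing, but leaves it $\lambda$-minimal. The number of its roots is then locally constant, and the charge has no effect on nearby configurations.

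We need three elementary properties of $N$. By \eqref{high}, each point with $|\Theta(x)|\ge0.2$ accounts for a fixed amount of size in $D_d(x)\times(d,2d)$, so $N_{0.2}\le C\EE$. Next, the conversions in Theorem \ref{transfer} change $\Theta$ uniformly by $o(1)$. Because $N$ is an average over thresholds, they change $N$ by $o(1)$. Finally, an alteration in $Q_R(x)$, $R\ge1$, changes $N$ by at most $C_2R^2$.

Define the absolute constants
$$\gamma=\frac\lambda{4C_2},\qquad\kappa=\min\Big(\kappa_0,\frac{\lambda^2}8,\frac\gamma{2C_1}\Big).$$
To prove Theorem \ref{main} it suffices to show that every sequence $\eps_n\to0$ has a subsequence along which its conclusions hold, with $c_0$ absolute.

Given the sequence, let $h_*$ be the infimum of those $h>0$ for which $\limsup E_h<0$ along some bounded sequence of configurations indexed by a subsequence. By Theorem \ref{transfer} it does not matter which kind of configuration is used, and $h_-\le h_*\le h_+/2$. Along bounded sequences $W$ is bounded, so $E_{h_*}\ge-o(1)$. Consequently
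\begin{equation}\label{critical}
E_h\ge-\kappa\EE-o(1),\qquad h\in\mathcal I:=[(1+\tfrac12\kappa)h_*,(1+\kappa)h_*],
\end{equation}
uniformly over configurations of bounded size.

Along a subsequence there are half configurations of bounded size whose energy is negative and bounded away from zero for $h\in\mathcal I$. Superposing a fixed number of very distant horizontal translates and converting them, we obtain full configurations $w_n^0$ of bounded size with $E_h(w^0_n)\le-1$. Choose $N_0\ge\sup N(w_n^0)$ and $K_0\ge\max(\sup\EE(w_n^0),2C_1N_0+4)$. Define
$$\Lambda=E_h+\gamma(N-N_0)_++2\kappa(\EE-K_0)_+ .$$
Let $\mathcal W$ be the set of full configurations with $\EE\le2K_0+1/\lambda+1$. Then $\inf_{\mathcal W}\Lambda\le-1$, and $W$ is bounded on $\mathcal W$ for large $n$.

\begin{lemma}\label{well}
For large $n$ and all $h\in\mathcal I$, every $w\in\mathcal W$ with $\Lambda(w)\le\inf_{\mathcal W}\Lambda+\lambda/8$ has the following properties.
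\begin{itemize}
\item[(i)] $\EE(w)\le K_0-2$.
\item[(ii)] $N_s(w)=N(w)\ge1$ for $s\in[0.3,0.7]$.
\item[(iii)] If $|\Theta(x)|\ge0.3$, then $|\Omega\cap(D_d(x)\times(d,3d))|\ge c_1\eps^2$.
\end{itemize}
\end{lemma}
\noindent{\bf Proof.} Consider any sequence of such $h$ and $w$, and convert $w$ into a half configuration $v$. Then $\Lambda(v)\le\inf_{\mathcal W}\Lambda+\lambda/8+o(1)\le-\frac12$, and \eqref{critical} gives $\EE(v)\le2K_0+o(1)$.

Every $v'$ with $\EE(v')\le\EE(v)+1/\lambda$ converts into an element of $\mathcal W$, so that $\Lambda(v')\ge\inf_{\mathcal W}\Lambda-o(1)$. If $v'$ agrees with $v$ outside $Q_R(x)$, it follows that
$$E_h(v')-E_h(v)\ge-\lambda/8-\gamma C_2R^2-2\kappa/\lambda-o(1)\ge-\lambda R^2 .$$
Thus $v$ is $\lambda$-minimal.

By \eqref{critical}, Theorem \ref{count}(iii) applies with $\eta=o(1)$, and so $\EE(v)\le C_1N(v)+o(1)$. Hence
$$\tfrac12+\gamma(N(v)-N_0)_+\le-E_h(v)\le\kappa\EE(v)+o(1)\le\tfrac12\gamma N(v)+o(1).$$
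The integer $N(v)$ therefore lies in $[1,2N_0]$, and $\EE(v)\le K_0-4+o(1)$. The choice $v'=v$ shows that $\Lambda(w)-\Lambda(v)\le\lambda/8+o(1)$, whence $\EE(w)\le\EE(v)+1$. This proves (i). Parts (ii) and (iii) follow from Theorem \ref{count}(i), (ii).\qed

\subsection{Proof of Theorem \ref{main}}\label{limit}

Fix a large $n$; constants may now depend upon it and upon $M$. Since $W$ is bounded on $\mathcal W$, finitely many configurations realise $\inf_{\mathcal W}\Lambda$ to within $\lambda/32$ for all $h\in\mathcal I$.

As $\iota\to0$, conditions \eqref{law} and \eqref{near} force $V_\Omega(b)\to\frac12\eps^2|b|^2$ in $\Omega$, locally uniformly in $b$. By dominated convergence, $\RR\le\lambda/32$ on this finite set when $\iota$ is small. Put
$$\tilde E=E_h+\RR,\qquad\tilde\Lambda=\Lambda+\RR,$$
and call $w\in\mathcal W$ \emph{low} if $\tilde\Lambda(w)\le\inf_{\mathcal W}\tilde\Lambda+\lambda/16$. Since $\RR\ge0$, a low configuration satisfies Lemma \ref{well} and has $\RR\le\lambda/8$.

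Call a full configuration $w'$ a \emph{neighbour} of $w$ if
$$\|\Theta'-\Theta\|_\infty\le0.1,\qquad h|W'-W|\le\tfrac12,\qquad\tilde E(w')\le\tilde E(w)+\tfrac12 .$$
A neighbour of a low configuration has $\EE(w')\le K_0$, and by Lemma \ref{well}(ii),
\begin{equation}\label{trap}
N(w')=N(w),\qquad\tilde\Lambda(w')-\tilde\Lambda(w)=\tilde E(w')-\tilde E(w).
\end{equation}

\subsubsection*{Existence}

Let $w_j=(\Omega_j,b_j)$ be a low minimising sequence for $\tilde\Lambda$ in $\mathcal W$. By convexity, $\tilde E$ decreases along the segment from $b_j$ to the flux of $\Omega_j$. Applying \eqref{trap} in small steps, we may assume that $b_j=\nabla F_{\Omega_j}(\nabla u_j)$ is that flux. After a horizontal translation, $|\Theta_j(0)|\ge0.7$.

The bound on $P$ controls the perimeter locally. Along a subsequence, therefore, $\Omega_j\to\Omega$ in $L^1_{\mathrm{loc}}$ and $u_j\rightharpoonup u$ in $H^1_{\mathrm{loc}}$ (modulo constants). Testing $\nabla\cdot b_j=0$ with a cut-off of $u_j-u$ and using uniform convexity shows that the second convergence is strong. Thus $b_j\to b=\nabla F_\Omega(\nabla u)$ in $L^2_{\mathrm{loc}}$, and $b\in L^2$ is solenoidal. The functionals $P$ and $G$ are lower semicontinuous on open sets, the former because $|n|-n_3$ is convex and nonnegative. Hence $\Omega$ is admissible, with flux $b$.

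\subsubsection*{Stability}

Let $\Omega'$ be admissible with flux $b'$ and $|\Omega'\triangle\Omega|<\infty$. Define
$$\Omega_j'=(\Omega'\cap B_{R_j})\cup(\Omega_j\setminus B_{R_j}),\qquad w_j'=(\Omega_j',\,b_j+b'-b).$$
Here $R_j\to\infty$ so slowly that $|(\Omega_j\triangle\Omega)\cap B_{R_j+1}|$ and $\|b_j-b\|_{L^2(B_{R_j+1})}$ tend to zero. By slicing we also arrange that $\HH^2((\Omega_j\triangle\Omega')\cap\partial B_{R_j})\to0$.

Then $1_{\Omega_j'}-1_{\Omega_j}\to1_{\Omega'}-1_\Omega$ in $L^1$. Moreover $D(\Omega_j,\Omega_j';b'-b)\to D(\Omega,\Omega';b'-b)$, since outside $\Omega_j'\triangle\Omega_j$ the integrand is dominated by $|b'-b|^2$. Lemma \ref{dual} and the lower semicontinuity of $P$ and $G$ give
\begin{equation}\label{glue}
\limsup\big(\tilde E(w_j')-\tilde E(w_j)\big)\le\JJ(\Omega')-\JJ(\Omega).
\end{equation}
Furthermore $\Theta_j'-\Theta_j$ is the function $\Theta$ associated with $b'-b$, and
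$$W(w_j')-W(w_j)=W(\Omega_j,b'-b)+\int(1_{\Omega'}-1_\Omega)b_3'+o(1).$$
The linear functionals $W(\Omega_j,\cdot)$ are uniformly bounded on solenoidal fields, because $(\Omega_j,\beta)\in\mathcal W$ when $\|\beta\|_2\le1$.

Suppose that $|\Omega'\triangle\Omega|$ is small and $\JJ(\Omega')<\JJ(\Omega)$. Then $\|b'-b\|_2$ is small by Lemma \ref{dual}, so $w_j'$ is a neighbour of $w_j$ for large $j$. Now \eqref{trap} and \eqref{glue} contradict the minimising property of $w_j$. This proves part (i).

Let $\Omega^t$ be a path as in part (ii) with $\JJ(\Omega^t)\le\JJ(\Omega)+\lambda/32$; it suffices to consider its end point. By Lemma \ref{dual} its flux $b^t$ is continuous in $L^2$. Take a fine partition of $[0,1]$ and form the configurations $w_j^t$ at its points. For large $j$, induction with \eqref{trap} and \eqref{glue} shows that each is a neighbour of its predecessor, is low, and has the same $N$ as $w_j$. In particular $\JJ(\Omega^1)\ge\JJ(\Omega)$.

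Choose $R\ge5d$, independent of $j$, such that $|\Theta_j^1-\Theta_j|\le0.1$ outside $D_R$. Suppose that $|\Theta_j^1|<0.6$ on $D_R$. Then the points realising $N_{0.6}(w_j^1)$, together with the origin, show that $N_{0.5}(w_j)\ge N(w_j)+1$, which is false. Lemma \ref{well}(iii) therefore applies to $w_j^1$ at a point of $D_R$, and $\Omega^1$ has positive volume above the scaled height $d$. This proves part (ii), with
$$h_0=(1+\tfrac12\kappa)h_*,\qquad c_0=\min(h_-,1/h_+,\kappa/4,\lambda/32,d).$$

\subsubsection*{Regularity and decay}

We return to the unscaled variables and assume that $M$ is bounded. By \eqref{Maxwell} and the Calder\'on--Zygmund estimates, $\nabla u$ and $b$ are bounded in $L^p$ on unit balls, uniformly in their centres, for every $p<\infty$. Lemma \ref{dual} with $\beta=0$ gives
\begin{equation}\label{almost}
\MM(\Omega)-\MM(\Omega')\le C|\Omega'\triangle\Omega|^{5/6}
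\end{equation}
for perturbations in a unit ball.

By part (i), locally $\Per(\Omega;B_r)\le\Per(\Omega';B_r)+Cr^{5/2}$ whenever $r$ is small and $\Omega'\triangle\Omega\Subset B_r$. By Tamanini's theorem \cite{Ta}, the boundary of such a set in $\R^3$ is a $C^{1,1/4}$ surface. It is a graph of small slope near any of its points at which the excess $r^{-2}\int_{B_r\cap\partial\Omega}(1-n_3)$ and $r$ are small, with thresholds depending only upon $C$.

Compare $\Omega$ with $\Omega\setminus B_r$ in $\{z>-1\}$ and with $\Omega\cup B_r$ in $\{z<1\}$. The gravitational cost is at most the volume changed. The usual isoperimetric argument with \eqref{almost} thus gives uniform lower density bounds for $\Omega$ in the first region and for its complement in the second. Since $G<\infty$, it follows that $z\to0$ as $|X|\to\infty$ on $\partial\Omega$. Since $P<\infty$, the excess also tends to zero. Hence $\partial\Omega$ is a graph near infinity, with the stated properties.

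Higher regularity follows by freezing coefficients. Flatten $\partial\Omega$ locally, and let $u_0$ solve the equation frozen on each side of the plane in $B_R$, with the boundary values of $u$. For every $\eta>0$ one has $\int_{B_R}|\nabla(u-u_0)|^2\le CR^{7/2-\eta}$. The tangential derivatives of $u_0$ satisfy a linear uniformly elliptic equation across the plane, so De Giorgi's theorem and Caccioppoli's inequality apply to them. The equation controls the remaining second derivative on each side. For some $\alpha>0$, the mean square oscillation of $\nabla u$ on a half-ball of radius $r$ is therefore at most
$$CR^{-\eta}\big((r/R)^{2\alpha}+(R/r)^3R^{1/2}\big).$$
Taking $r=R^{13/12}$ and $\eta$ small, we conclude from Campanato's criterion that $\nabla u$ is H\"older continuous up to $\partial\Omega$ on each side. The first variation of $\JJ$ now gives \eqref{Young}. Alternating the Schauder estimates for \eqref{Young} and for the transmission problem \eqref{Maxwell} \cite{LU} shows that $\partial\Omega$ is smooth and that $u$ is smooth up to it on each side.

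\subsubsection*{Connectedness}

This is Earnshaw's argument against levitation. There is only one unbounded component, so suppose that $\Omega$ has a bounded component $K$. Write $u=u_{\mathrm e}+\psi$, where $\psi$ is the decaying solution of $\Delta\psi=-\nabla\cdot(1_K\mathbf M)$. Then $u_{\mathrm e}$ is harmonic near $\bar K$.

Translate $K$, its magnetisation and $\psi$ by a small vector $Y$, and denote the results by $\Omega'$, $\mathbf M'$ and $u'$. Apply Lemma \ref{dual} with $b+\beta=\nabla u'+\mathbf M'$. In the ferrofluid $F_\Omega^*(p+\mathbf M)\le\frac12|p|^2+\Pi^*(\mathbf M)$, with equality precisely when $\mathbf M=\nabla\Pi(p)$. Hence
\begin{align*}
0\le\JJ(\Omega')-\JJ(\Omega)&\le|K|Y_3+\tfrac12\|\nabla(u'-u)\|_2^2-\int\nabla u\cdot(\mathbf M'-\mathbf M)\\
&=|K|Y_3-\int_K\mathbf M\cdot\big(\nabla u_{\mathrm e}(X+Y)-\nabla u_{\mathrm e}(X)\big)\dd X .
\end{align*}
The last expression is harmonic in $Y$ and vanishes at $Y=0$, so it vanishes identically. Equality therefore holds throughout. Since $\nabla\Pi$ is injective, it follows that $\nabla u_{\mathrm e}(X+Y)=\nabla u_{\mathrm e}(X)$ on $K$. The expression then equals $|K|Y_3$, which is a contradiction. This completes the proof of Theorem \ref{main}.\qed

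\end{document}
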